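\documentclass[12pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\Ql{\mathbb{Q}_\ell}
\def\CD{{\cal D}}
\def\CG{{\cal G}}
\def\Aut{{\rm Aut}}
\def\ord{{\rm ord}}
\def\Sw{{\rm Sw}}
\def\der{\partial}
\def\s{\sigma}
\def\D{\Delta}
\def\ba{{\bf a}}
\def\hE{\widehat{E}}
\def\oK{\overline{K}}

\begin{document}

\title{Purely inseparable endomorphisms of the plane and embeddings of the line in prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a perfect field of characteristic $p>0$ and $P_2=K[x,y]$. It is proved that {\em every} purely inseparable endomorphism of $P_2$ is a product of automorphisms and copies of the partial Frobenius $(x,y)\mapsto (x^p,y)$; and that {\em every} closed embedding of the affine line in the affine plane is obtained from a coordinate axis by automorphisms and partial Frobenius maps. The second result settles the classification conjecture for lines in characteristic $p$, which takes the place of the Abhyankar--Moh--Suzuki Theorem. On the way, all the translates $f-\lambda$ of a line $f$ are shown to be lines. As an application, generators are found for the automorphism group of the ring $\CD(P_2)$ of differential operators.

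$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Derivations of negative degree.
\item Purely inseparable endomorphisms of $P_2$.
\item The translates of a line.
\item Classification of the embeddings of the line.
\item Generators for the group $\Aut_K(\CD(P_2))$.
\end{enumerate}
\end{abstract}

\section{Introduction}

The following notation is fixed: $K$ is a perfect field of characteristic $p>0$ with algebraic closure $\oK$; the letter $q$ stands for a power of $p$; $A^q:=\{a^q\,|\,a\in A\}$ for a commutative $K$-algebra $A$; $P_2:=K[x,y]$; $R:=\bigcup_qK[x^{1/q},y^{1/q}]$ is the perfection of $P_2$; and $\CD(P_2)$ is the ring of differential operators on $P_2$. A pair of generators of the $K$-algebra $P_2$ is called a pair of {\em coordinates}. The {\em partial Frobenius} is the $K$-algebra homomorphism
$$\varphi:P_2\to P_2,\qquad x\mapsto x^p,\quad y\mapsto y.$$

Bavula \cite{Bav-Frob} related the automorphisms of a polynomial algebra, the automorphisms of its ring of differential operators, and the extensions of the Frobenius to that ring. In two variables, finding generators for $\Aut_K(\CD(P_2))$ leads to an old problem about the Frobenius on the affine plane. We solve this problem together with its companion, the classification of lines.

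\medskip

{\bf Purely inseparable endomorphisms of the plane}. A $K$-algebra endomorphism $\psi$ of $P_2$ is {\em purely inseparable} if $P_2^q\subseteq\psi(P_2)$ for some $q$. When $K=\oK$, these are exactly the injective polynomial maps $K^2\to K^2$, by the Ax--Grothendieck Theorem and Zariski's Main Theorem. The automorphisms of $P_2$ are products of affine and triangular ones, by Jung \cite{Jung} and van der Kulk \cite{vdK}. Ganong \cite{Gan82} described the purely inseparable endomorphisms with $q=p$, and the general problem was studied by Daigle \cite{Dai94}. The next theorem gives the answer for all $q$.

\begin{theorem}\label{Jung}
{\rm (Factorization of purely inseparable endomorphisms)}
\begin{enumerate}
\item Let $B=K[u,v]$ be a proper subalgebra of $P_2$ that contains $P_2^q$ for some $q$. Then $B\subseteq K[x^p,y]$ for a suitable choice of coordinates $x,y$.
\item Every purely inseparable endomorphism of $P_2$ is a product of automorphisms of $P_2$ and copies of $\varphi$.
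\item The group $\Aut_K(R)$ is generated by $\Aut_K(P_2)$ and $\varphi$.
\end{enumerate}
\end{theorem}

{\bf Embeddings of the line in the plane}.

{\it Definition}. An {\bf embedding} is a pair $(\xi,\eta)$ of polynomials in $t$ such that $K[\xi,\eta]=K[t]$. A polynomial $f\in P_2$ is a {\bf line} if $P_2/(f)\simeq K[t]$.

\medskip

In characteristic zero, an automorphism of the plane takes any given embedding to $(t,0)$ (Abhyankar and Moh \cite{AM}, Suzuki \cite{Suz}). Segre \cite{Seg} and Nagata \cite{Nag} showed that this fails in prime characteristic; their lines underlie Gupta's counterexamples to Zariski cancellation \cite{Gup}. Several people conjectured independently that all embeddings are reached once partial Frobenius maps are allowed. The conjecture is recorded in the introduction to \cite{Gan85}; see also Moh \cite{Moh}, the partial results of Daigle \cite{Dai90,Dai91} and the survey \cite{Gan11}. We prove it.

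\begin{theorem}\label{Lines}
{\rm (Classification of embeddings)} A pair of polynomials in $K[t]$ is an embedding iff it is obtained from $(t,0)$ by finitely many moves of the following two types:
\begin{enumerate}
\item[{\rm (A)}] $(\xi,\eta)\mapsto(u(\xi,\eta),v(\xi,\eta))$, where $u,v$ are coordinates of $P_2$;
\item[{\rm (F)}] $(\xi,\eta)\mapsto(\xi,\eta^p)$, provided that $d\xi/dt\in K^*$.
\end{enumerate}
\end{theorem}

{\it Example}. A Segre--Nagata embedding arises as follows:
$$(t,0)\mapsto(t,t^p)\mapsto(t+t^{sp},t^p)\mapsto(t+t^{sp},t^{p^2}).$$

It was not even known whether the translates of a line are lines. Ganong proved that the two statements of the next theorem are equivalent when $K=\oK$. Whether they hold for all lines is posed as an open question in \cite{Gan11} and \cite[Section 1]{Dai15}.

\begin{theorem}\label{Transl}
Let $f\in P_2$ be a line. Then
\begin{enumerate}
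\item $f-\lambda$ is a line for every $\lambda\in K$;
\item $P_2^q[f]=K[f,g]$ for some $q$ and some $g\in P_2$.
\end{enumerate}
\end{theorem}

In characteristic zero, one of the two degrees of an embedding divides the other. This remains true up to a power of $p$.

\begin{corollary}\label{Deg}
Let $(\xi,\eta)$ be an embedding with $\deg\xi=en$ and $\deg\eta=em$, where $e,m,n\geq1$ and $\gcd(m,n)=1$. Then $m$ or $n$ belongs to $\{1,p,p^2,\ldots\}$.
\end{corollary}

{\bf The group $\Aut_K(\CD(P_2))$}. Dixmier \cite{Dix} found generators for the automorphism group of the first Weyl algebra in characteristic zero. The corresponding problem for the other rings $\CD(P_n)$ is raised in \cite{Bav-Laur}. Let $\theta$ be conjugation by the $K$-linear bijection
\begin{equation}\label{Theta}
\Theta:P_2\to P_2,\qquad x^iy^{pj+r}\mapsto x^{pi+r}y^j\qquad(0\leq r<p).
\end{equation}
It is an automorphism of $\CD(P_2)$ with $\theta(x)=x^p$ and $\theta(y)^p=y$, see Section \ref{DIFF}.

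\begin{theorem}\label{AutD}
\begin{enumerate}
\item The group $\Aut_K(\CD(P_2))$ is generated by the inner automorphisms, $\Aut_K(P_2)$ and $\theta$.
\item Its quotient by the inner automorphisms is the amalgamated product
$$\Aut_K(K[x,y])*_I\Aut_K(K[x^p,y]),$$
where $I$ is the group of $K$-automorphisms of $K[x,y]$ that map $K[x^p,y]$ onto itself.
\end{enumerate}
\end{theorem}

{\bf The ideas of the proofs}. Rentschler \cite{Ren} deduced Jung's Theorem from the triangularization of locally nilpotent derivations. We also triangularize a derivation, but ours comes with no group action. What it has is negative degree along a `positive' divisor at infinity. Counting its zeros at infinity, with an estimate in the spirit of the Noether--Fano inequality, we show that it has negative weighted degree in suitable coordinates (Sections \ref{DER} and \ref{INSEP}).

For Theorem \ref{Transl}, an Euler characteristic computation shows that the pencil of translates of a line has {\em tame} monodromy. On the other hand, the singularity of the line at infinity is governed by powers of $p$. The two facts together force the genus of the pencil to be zero (Section \ref{TRANS}). This step is close in spirit to Saito's criterion for tame reduction of curves \cite{Sai}.

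\section{Derivations of negative degree}\label{DER}

The aim of this section is Theorem \ref{Key}, on which the proof of Theorem \ref{Jung} rests. Here $K=\oK$.

\medskip

{\bf Completions of the plane}. A {\em completion} is a surface $X$ obtained from $\PP^2$ by finitely many blow-ups at points outside $\A^2={\rm Spec}\,P_2$. Its boundary $\D=X\setminus\A^2$ is a tree of projective lines with normal crossings. A point of $\D$ is {\em free} if it lies on one component, and a {\em corner} if it lies on two.

The components of $\D$ are a basis of the unimodular lattice ${\rm Pic}(X)$. Let $\{Z_E\}$ be the dual basis, as in \cite{FJ}. Thus $Z_E$ is the divisor supported on $\D$ with $Z_E\cdot E=1$ and $Z_E\cdot E'=0$ for the other components $E'$. For any divisor $W$ supported on $\D$,
\begin{equation}\label{coef}
W\cdot Z_E=\mbox{the coefficient of $E$ in $W$}.
\end{equation}
Under a further blow-up, $Z_E$ is replaced by its pullback, for which we keep the same symbol.

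\medskip

{\it Definition}. A boundary component $G$ is {\bf positive} if $Z_G\cdot Z_E>0$ for all boundary components $E$.

\medskip

By (\ref{coef}), this says that $Z_G$ is effective with support $\D$. So the condition does not depend on the completion that contains $G$.

Let $E_0$ be a boundary component of a completion $X_0$. A {\em tower} is a sequence $X_0\leftarrow X_1\leftarrow\cdots$ in which $X_j$ is the blow-up of $X_{j-1}$ at a point $o_j\in E_{j-1}$, with exceptional curve $E_j$, and the point $o_1$ is free. Write $Z_j:=Z_{E_j}$, and let $\hE_j$ be the total transform of $E_j$. Checking intersection numbers gives
\begin{equation}\label{Zrec}
\begin{array}{lll}
Z_j=Z_{j-1}-\hE_j, & Z_j^2=Z_{j-1}^2-1, & \mbox{if $o_j$ is free};\\[3pt]
Z_j=Z_{j-1}+Z_i-\hE_j, & Z_j^2=(Z_{j-1}+Z_i)^2-1, & \mbox{if }o_j=E_{j-1}\cap E_i,
\end{array}
\end{equation}
where $0\leq i<j-1$ in the second line.

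An interval of indices $[s,t]$ is a {\em block} if $o_s$ is free and $o_{s+1},\ldots,o_t$ are corners. Choose local coordinates $z,w$ at $o_s$ with $E_{s-1}=\{z=0\}$. All the blow-ups of the block are toric in these coordinates. Hence $\ord_{E_t}$ is the monomial valuation with
\begin{equation}\label{block}
\ord_{E_t}(z)=\alpha,\qquad\ord_{E_t}(w)=\beta,\qquad\alpha\geq\beta\geq1,
\end{equation}
and $\alpha=\beta=1$ if $t=s$.

\medskip

{\bf Zeros of a derivation at infinity}. A $K$-derivation $D$ of $P_2$ is {\em primitive} if $\gcd(Dx,Dy)=1$. Fix such a derivation. Its {\em degree} along a boundary component $E$ is
$$a(E):=\max_{0\neq f\in P_2}\big(\ord_E(f)-\ord_E(Df)\big).$$
The maximum is the same over all nonzero rational functions. So $a(E)$ is the least integer $a$ such that $z^aD$ is a logarithmic vector field at the generic point of $E=\{z=0\}$. Put $\ba_X:=\sum_Ea(E)E$. Then $D$ is a section of the rank two bundle $T_X(-\log\D)\otimes{\cal O}(\ba_X)$ with finitely many zeros. Let $\mu(o)\geq0$ be the length of its zero scheme at a point $o$.

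The next lemma is a logarithmic form of a standard formula for foliations, cf.\ \cite{Bru}.

\begin{lemma}\label{Index}
Let $E$ be the exceptional curve of the blow-up of a point $o\in\D$. Put $b:=\sum_{E'\ni o}a(E')-a(E)$. Let $\varepsilon=1$ if $o$ is free and $\varepsilon=0$ otherwise. Then
$$\mu(o)=b^2+\varepsilon b+\sum_{o'\in E}\mu(o').$$
\end{lemma}

{\it Proof}. Let $\kappa_X:=c_1(\Omega_X(\log\D))$. The residue sequence gives $c_2(\Omega_X(\log\D))=\chi(X)-\chi(\D)=1$. So the total number of zeros of $D$ on $X$ is
$$1-\kappa_X\cdot\ba_X+\ba_X^2.$$
On the blow-up $\pi:X'\to X$ we have $\kappa_{X'}=\pi^*\kappa_X+\varepsilon E$ and $\ba_{X'}=\pi^*\ba_X-bE$. Hence the total drops by $b^2+\varepsilon b$. Nothing changes away from $o$. $\Box$

\begin{lemma}\label{Block}
If $[s,t]$ is a block and $a(E_s)\geq1$, then $a(E_t)\geq a(E_s)$.
\end{lemma}

{\it Proof}. We use the notation of (\ref{block}). The forms $dz/z$ and $dw/w$ are a basis of the logarithmic forms at the generic point of $E_t$. Therefore $a(E_t)$ is the maximum of $-\alpha k-\beta l$ over the monomials $z^kw^l$ that occur in $Dz/z$ or $Dw/w$. The same holds for $E_s$ with $\alpha=\beta=1$. Since $Dz,Dw\in K[[z,w]][z^{-1}]$, all these monomials have $l\geq-1$. Take one with $-k-l=a(E_s)$. Then
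$$a(E_t)\geq\alpha\,a(E_s)+(\alpha-\beta)l\geq\alpha(a(E_s)-1)+\beta\geq a(E_s).\quad\Box$$

Let $\deg_{n,m}$ be the weighted degree on $P_2$ for which $x$ has weight $n$ and $y$ has weight $m$.

\begin{theorem}\label{Key}
Let $D$ be a primitive derivation of $P_2$, and let $G$ be a positive boundary component with $a(G)<0$. Suppose that $(-\ord_G(x),-\ord_G(y))$ is a positive multiple of $(n,m)$, where $m,n\geq2$ are coprime. Then
$$\deg_{n,m}(Dx)<n\qquad\mbox{and}\qquad\deg_{n,m}(Dy)<m.$$
\end{theorem}

{\it Proof}. Let $X_0$ be a toric completion with a boundary component $E_0$ such that $\ord_{E_0}=-\deg_{n,m}$. We have to show that the number
$$a:=a(E_0)=\max\{\deg_{n,m}(Dx)-n,\ \deg_{n,m}(Dy)-m\}$$
is negative. Assume that $a\geq0$. Then $G\neq E_0$. By the hypothesis on $\ord_G(x)$ and $\ord_G(y)$, the centre of $\ord_G$ on $X_0$ is a point $o_1$ of the one-dimensional torus orbit in $E_0$. Blowing up the successive centres of $\ord_G$ gives a tower with $E_N=G$ for some $N$.

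Write $a_j:=a(E_j)$, and let $b_j,\varepsilon_j$ be the numbers attached to $o_j$ in Lemma \ref{Index}. Let $r$ be the least index with $a_r<0$, so that $1\leq r\leq N$. Let $s\leq r$ be the largest index for which $o_s$ is free. We estimate $\mu(o_1)$ from both sides.

\medskip

{\em Step 1}:
\begin{equation}\label{upper}
\mu(o_1)<\frac{a^2}{mn}+a+1.
\end{equation}
Let $z$ be a Laurent monomial in $x,y$ of weighted degree $-1$. Near $o_1$, it is an equation of $E_0$, and $dx/x$, $dy/y$ are a basis of the logarithmic forms. So $\mu(o_1)$ is the colength of the ideal $(z^aDx/x,\ z^aDy/y)$.

Suppose that $a=0$. Since $m,n\geq2$ are coprime, $x$ is the only monomial of weight $n$ and $y$ is the only monomial of weight $m$. So the two generators of the ideal are constant on $E_0$. These constants are not both zero, whence $\mu(o_1)=0$.

Suppose that $a>0$. Then $Dx$ and $Dy$ are nonzero, as $D$ is primitive. Near $o_1$, the surface $X_0$ is isomorphic to the weighted projective plane $\PP(1,n,m)$. The two generators are local equations of the curves obtained by homogenizing $Dx$ and $Dy$ to degrees $a+n$ and $a+m$. These curves have no common component, by primitivity and the definition of $a$. By B\'ezout's Theorem,
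$$\mu(o_1)\leq\frac{(a+n)(a+m)}{mn}=\frac{a^2}{mn}+a\Big(\frac1m+\frac1n\Big)+1.$$
This proves (\ref{upper}), because $\frac1m+\frac1n<1$.

\medskip

{\em Step 2}:
\begin{equation}\label{linear}
a_s\leq0\qquad\mbox{and}\qquad\sum_{j\leq s}\varepsilon_jb_j\geq a-a_s.
\end{equation}
The first inequality follows from Lemma \ref{Block} for the block $[s,r]$, since $a_r<0$. Let $1=s_1<\cdots<s_k=s$ be the indices of the free points up to $s$. For $i<k$ we have
$$a_{s_{i+1}-1}\geq a_{s_i}.$$
Indeed, this is Lemma \ref{Block} if $a_{s_i}\geq1$, and otherwise it holds because $a_{s_{i+1}-1}\geq0$. Since $b_{s_i}=a_{s_i-1}-a_{s_i}$, summing over $i$ gives the second inequality.

\medskip

{\em Step 3}:
\begin{equation}\label{quadr}
\sum_{j\leq s}b_j^2\geq\frac{a^2}{mn}.
\end{equation}
By (\ref{coef}), the divisor $Z_{s-1}$ equals $(Z_{s-1}^2)E_{s-1}$ near the free point $o_s$. The curve $G$ lies over $o_s$, so its coefficient $Z_{s-1}\cdot Z_G$ in the pullback of $Z_{s-1}$ is a positive multiple of $Z_{s-1}^2$. As $G$ is positive, the integer $Z_{s-1}^2$ is at least $1$. Hence $Z_s^2\geq0$, by (\ref{Zrec}).

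Each curve $x^m=\lambda y^n$, $\lambda\in K^*$, meets the boundary of $X_0$ only in $E_0$, transversally, at a single point that determines $\lambda$. So it has class $Z_0$, and two such curves meet only at the origin. This gives $Z_0^2=mn$. By (\ref{Zrec}) and the definition of $b_j$,
$$Z_s=eZ_0-\sum_{j\leq s}e_j\hE_j,\qquad\ba_{X_s}=\ba_{X_0}-\sum_{j\leq s}b_j\hE_j,$$
where $e\geq1$ and the $e_j$ are integers, and $\ba_{X_0}$ is pulled back to $X_s$. The inequalities $Z_s^2\geq0$ and $\ba_{X_s}\cdot Z_s=a_s\leq0$ now read
$$\sum_{j\leq s}e_j^2\leq e^2mn,\qquad ea\leq\sum_{j\leq s}e_jb_j.$$
Since $a\geq0$, the Cauchy--Schwarz inequality yields (\ref{quadr}).

\medskip

{\em Step 4}. If $s=r$ then $-a_s\geq1$. If $s<r$ then $o_r$ is the intersection of two components of nonnegative degree, and so $b_r\geq1$. In both cases $-a_s+\sum_{s<j\leq r}b_j^2\geq1$. By Lemma \ref{Index}, (\ref{linear}) and (\ref{quadr}),
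$$\mu(o_1)\geq\sum_{j\leq r}(b_j^2+\varepsilon_jb_j)\geq\frac{a^2}{mn}+a-a_s+\sum_{s<j\leq r}b_j^2\geq\frac{a^2}{mn}+a+1.$$
This contradicts (\ref{upper}). $\Box$

\section{Purely inseparable endomorphisms of $P_2$}\label{INSEP}

This section contains the proof of Theorem \ref{Jung}. The field $K$ is again any perfect field of characteristic $p$.

Let $B=K[u,v]$ be as in Theorem \ref{Jung}.(1), and let $M\subset L$ be the fields of fractions of $B$ and $P_2$. Since $B$ is normal, $P_2\cap M=B$; in particular $M\neq L$. Statement 1 is clear if $B\subseteq P_2^p$, so we assume that $B\not\subseteq P_2^p$. Then the field $ML^p$ lies strictly between $L^p$ and $L$, whence $[L:ML^p]=p$. For $\vartheta\in L\setminus ML^p$ we get $L=M(\vartheta)L^p$, and by iteration $L=M(\vartheta)$.

Put $q:=[L:M]$. Then $P_2^q\subseteq B$ and $\vartheta^q\notin M^p$. The $M$-derivations of $L$ are the multiples of $\der/\der\vartheta$. Let $D$ be such a multiple that is a primitive derivation of $P_2$. For $f\in P_2$, define
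$$\deg_B(f):=\mbox{the total degree of $f^q$ as a polynomial in $u,v$}.$$

\begin{lemma}\label{Lower}
$\deg_B(Df)<\deg_B(f)$ for all nonzero $f\in P_2$.
\end{lemma}

{\it Proof}. Write $f=\sum c_i\vartheta^i$ with $c_i\in M$. Then $f^q=\sum c_i^q(\vartheta^q)^i$, and so $d(f^q)=(\der f/\der\vartheta)^q\,d(\vartheta^q)$ in $\Omega_{M/K}$. Here $d(\vartheta^q)\neq0$. Therefore there are $h_1,h_2\in M$, not both zero and independent of $f$, such that
$$\frac{\der f^q}{\der u}=(Df)^qh_1,\qquad\frac{\der f^q}{\der v}=(Df)^qh_2.$$
Taking $f=x$ and $f=y$, and using $\gcd(Dx,Dy)=1$, we see that $h_1,h_2\in P_2\cap M=B$. It remains to compare the degrees in $u,v$. $\Box$

\begin{lemma}\label{Pos}
Let $K=\oK$. For any choice of coordinates $x,y$, there is a positive boundary component $G$ such that $-\ord_G$ is a positive multiple of $\deg_B$.
\end{lemma}

{\it Proof}. The map $(u,v):\A^2\to\A^2$ extends to a surjective morphism $\pi:X\to\PP^2$ on some completion $X$. Let $\Lambda\subset\PP^2$ be the line at infinity. The map $(u,v)$ is finite, so the effective divisor $\pi^*\Lambda$ has support $\D$. The valuation $\ord_\Lambda$ of $M$ has only one extension to the purely inseparable extension $L$, namely $-\frac1q\deg_B$. So exactly one component $G$ of $\D$ maps onto $\Lambda$, and $-\ord_G$ is proportional to $\deg_B$. The other components are contracted. Hence $\pi^*\Lambda$ is a positive multiple of $Z_G$. $\Box$

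\medskip

{\bf Proof of Theorem \ref{Jung}}. 1. Choose coordinates $x,y$ for which the positive integer $\deg_B(x)+\deg_B(y)$ is minimal. Write $\deg_B(x):\deg_B(y)=n:m$ with $m,n$ coprime. We may assume that $n\leq m$. We claim that
\begin{equation}\label{neg}
\deg_{n,m}(Dx)<n,\qquad\deg_{n,m}(Dy)<m.
\end{equation}
If $n\geq2$, extend the scalars to $\oK$; this changes neither $q$, nor $D$, nor the degrees of $x$ and $y$. Then (\ref{neg}) follows from Theorem \ref{Key}, by Lemmas \ref{Lower} and \ref{Pos}.

Let $n=1$. The residue field of the valuation $-\deg_B$ is purely inseparable over $K(u/v)$, so the perfect field $K$ is algebraically closed in it. If the residue of $y/x^m$ were an element $\lambda\in K$, then $\deg_B(y-\lambda x^m)<\deg_B(y)$, contrary to minimality. So the residue is transcendental over $K$, and no cancellation occurs among monomials of equal weight. Thus $\deg_B$ is proportional to $\deg_{1,m}$, and (\ref{neg}) follows from Lemma \ref{Lower}.

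By (\ref{neg}), $Dx\in K$ and $Dy=h(x)\in K[x]$. If $Dx=0$, then $B\subseteq\ker D=K[x,y^p]$, and we interchange $x$ and $y$. Otherwise, scale $D$ so that $Dx=1$. The map $D^p$ is an $M$-derivation of $L$, hence a multiple of $D$. It kills $x$, so $D^p=0$. Then $h^{(p-1)}=D^py=0$, which means that $h=dH/dx$ for some $H\in K[x]$. In the coordinates $x$ and $y-H$ we have $D=\der/\der x$. Therefore $B\subseteq\ker D=K[x^p,y-H]$.

2. Let $\psi$ be purely inseparable and not an automorphism. By statement 1, $\psi(P_2)\subseteq\tau\varphi(P_2)$ for some $\tau\in\Aut_K(P_2)$. So $\psi=\tau\varphi\psi'$, where $\psi'$ is purely inseparable and defines a field extension of smaller degree. Now use induction.

3. The automorphism $F:(x,y)\mapsto(x^p,y^p)$ of $R$ lies in the group generated by $\Aut_K(P_2)$ and $\varphi$. If $\gamma\in\Aut_K(R)$ and $k\gg0$, then $\gamma F^k$ restricts to a purely inseparable endomorphism of $P_2$. Apply statement 2. $\Box$

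\medskip

{\it Remark}. The case $n\geq2$ does occur. For $p=2$ and $B=K[x,y^2+x^3]$, the minimal degrees are $2$ and $3$. This is why reduction of degrees alone does not prove Theorem \ref{Jung}.

\section{The translates of a line}\label{TRANS}

Theorem \ref{Transl} is proved in this section, independently of Theorems \ref{Jung} and \ref{Key}. Let $f$ be a line. Until the last paragraph of the section, $K=\oK$.

\medskip

{\bf The pencil of translates}. The closure $C$ of the curve $f=0$ in any completion has a single branch at infinity. Consider the infinite tower in which $X_0=\PP^2$, the curve $E_0$ is the line at infinity, and $o_{j+1}$ is the point at infinity of $C$ on $X_j$. Whenever $o_{j+1}$ is free, put $c_j:=C\cdot E_j$, computed on $X_j$. In that case $C$ is linearly equivalent to $c_jZ_j$ on $X_j$.

For large $j$, the curve $C$ is smooth and transversal to the boundary, and all the points $o_j$ are free. So $Z_j^2\to-\infty$, by (\ref{Zrec}). Let $h$ be the least index such that $o_{h+1}$ is free and $Z_h^2\leq0$. Put
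$$X:=X_h,\qquad E:=E_h,\qquad Z:=Z_h,\qquad c:=c_h.$$
The next lemma is essentially due to Ganong \cite{Gan79}. We prove it in the form that we need.

\begin{lemma}\label{Pencil}
\begin{enumerate}
\item $f$ defines a morphism $X\to\PP^1$ with connected fibres, and $f^*(0)=C$. The fibre $f^*(\infty)=cZ$ consists of all the boundary components except $E$. Moreover, $f|_E=\tau^c$ for a coordinate $\tau$ on $E\simeq\PP^1$.
\item $c$ is a power of $p$.
\item $\gcd(f_x,f_y)=1$, and the fibres $f^*(\lambda)$, $\lambda\in K$, are integral.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. We have $Z_0^2=1$, and $Z_{j-1}^2\geq1$ whenever $j\leq h$ and $o_j$ is free. Using (\ref{Zrec}) and induction on $j\leq h$, we obtain that $Z_j\cdot Z_i>0$ for all $i<j$, that $Z_j^2\geq0$, and that $Z_j^2\geq1$ if $o_j$ is a corner. Hence $Z^2=0$ and $o_h$ is free. By (\ref{coef}), $Z$ is effective and its support is the union of the boundary components other than $E$. This support is a tree that meets $E$ in one point and does not meet $C$.

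Since ${\rm div}(f)=C-cZ$, the map $f$ is a morphism. Its fibre $C$ is integral, so its Stein factorization is trivial. The function $f|_E$ has a single zero and a single pole, both of order $c$.

2. Suppose that a prime $l\neq p$ divides $c$. Let $Y$ be the normalization of $X$ in $K(x,y,f^{1/l})$. The cover $Y\to X$ has degree $l$ and is \'etale outside $C$. A tree of projective lines is simply connected, so the preimage of $Z$ is disconnected. This preimage is the fibre of $f^{1/l}:Y\to\PP^1$ over $\infty$. But the fibres of $f^{1/l}$ over $\Gm$ are isomorphic to fibres of $f$, hence connected. So all its fibres are connected, a contradiction.

3. A common divisor of $f_x$ and $f_y$ has no zeros on the smooth curve $f=0$, so it is a nonzero constant modulo $f$. Its degree is less than $\deg f$, so it is a constant. Thus $f$ has finitely many critical points on $\A^2$, and the fibres $f^*(\lambda)$ are reduced. A component $C'$ of such a fibre meets no boundary component except $E$. So $C'$ is linearly equivalent to a multiple of $Z$, and $C'^2=0$. By Zariski's Lemma, $C'$ is the whole fibre. $\Box$

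\medskip

{\bf Tameness of the monodromy}. Fix a prime $\ell\neq p$. Let $\CG$ be the restriction to $\A^1$ of the sheaf $R^1f_*\Ql$ for the morphism $f:X\to\PP^1$, and let $\rho$ be its generic rank. We use three standard results.
\begin{enumerate}
\item[(a)] The Grothendieck--Ogg--Shafarevich formula \cite{Ray}:
$$\chi_c(\A^1,\CG)=\rho-\Sw_\infty-\sum_{\lambda\in K}(\rho-\dim\CG_\lambda+\Sw_\lambda).$$
The Swan conductors $\Sw$ are nonnegative, and they vanish exactly at the points of tame ramification.
\item[(b)] For a proper flat morphism with geometrically integral fibres, specialization of fundamental groups is surjective \cite[Exp.\ X]{SGA1}. So each stalk $\CG_\lambda$ injects into the generic stalk.
\item[(c)] The Local Monodromy Theorem \cite[Exp.\ I]{SGA7}: an open subgroup of each inertia group acts unipotently on the generic stalk of $\CG$.
\end{enumerate}

\begin{lemma}\label{Tame}
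The sheaf $\CG$ is lisse on $\Gm$, and tamely ramified at $0$ and $\infty$.
\end{lemma}

{\it Proof}. The surface $f^{-1}(\A^1)$ is the disjoint union of $\A^2$ and an affine line in $E$, so its Euler characteristic is $2$. The fibres over $\A^1$ are integral, so $R^0f_*\Ql$ and $R^2f_*\Ql$ are constant of rank one there. It follows that $\chi_c(\A^1,\CG)=0$.

The normalization map $\PP^1\to C$ is bijective, whence $\CG_0=H^1(C,\Ql)=0$. Now (a) becomes
$$\Sw_0+\Sw_\infty+\sum_{\lambda\neq0}(\rho-\dim\CG_\lambda+\Sw_\lambda)=0.$$
By (b), all the terms are nonnegative. So they vanish, and the specialization maps at the points $\lambda\neq0$ are bijective. $\Box$

\medskip

{\bf Cyclic covers}. Fix $k\geq h$ such that, on $X_k$, the curve $C$ is smooth and meets the boundary $\D$ transversally at a free point. Let $N$ be a positive integer prime to $p$, and let $\zeta^N=f$. Let $Y$ be the minimal resolution of the normalization of $X_k$ in $K(x,y,\zeta)$. Then $\zeta:Y\to\PP^1$ is a morphism with connected fibres.

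\begin{lemma}\label{Rat}
Every component of the fibre $\zeta^{-1}(0)$ is a rational curve.
\end{lemma}

{\it Proof}. The cover is tame, and its branch locus lies in the normal crossing divisor $C+\D$. So its singularities are toric, and they are resolved by chains of rational curves.

Any other component of $\zeta^{-1}(0)$ lies over a component $G\simeq\PP^1$ of $f^{-1}(0)\subset X_k$. Put $d:=\gcd(N,\ord_Gf)$, and let $\varpi$ be a local equation of $G$. The function field of the component is obtained from that of $G$ by adjoining a $d$-th root of $(f/\varpi^{\ord_Gf})|_G$. This tame cover of $G$ can ramify only at the points where $G$ meets a component $G'$ of $C+\D$ with $d\nmid\ord_{G'}f$. By the Hurwitz formula, it suffices to show that there are at most two such points.

By the construction of the tower, $G$ meets at most three other components of $C+\D$. It meets three only if $G=E_t$, where $t>h$, the point $o_t$ is a corner and $o_{t+1}$ is free. Assume that this is the case.

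Consider first any block $[s,t]$ with $s>h$ and $o_{t+1}$ free, in the notation of (\ref{block}). Near $o_{t+1}$, the function $z$ is a unit times the $\alpha$-th power of an equation of $E_t$. Hence
$$c_{s-1}=\alpha c_t.$$
Starting from $c_h=c$ and using Lemma \ref{Pencil}.(2), we see by induction that $c_t$ and $\alpha$ are powers of $p$ for all these blocks.

For the block that ends in $G$ we have $t>s$. So $E_t$ does not meet the strict transform of $\{w=0\}$, and $w$ has order $\beta c_t$ on the branch $C$. Near $o_s$, write $f=z^ef_0$, where $f_0$ is a local equation of $C$. As $f_0$ is analytically irreducible, its Newton polygon is the single segment that joins $z^{\beta c_t}$ and $w^{\alpha c_t}$. Therefore a monomial valuation with weights $(\alpha',\beta')$, where $\beta'/\alpha'\geq\beta/\alpha$, takes the value $\alpha'(e+\beta c_t)$ on $f$.

This applies to $G$, and to its neighbour $G'$ in the chain of the block on the side away from $E_{s-1}$. The number $d$ is prime to $p$ and divides $\ord_Gf=\alpha(e+\beta c_t)$. So it divides $e+\beta c_t$, and hence $\ord_{G'}f$. Thus the cover of $G$ is unramified at $G\cap G'$. $\Box$

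\begin{proposition}\label{Genus}
$\rho=0$.
\end{proposition}

{\it Proof}. Suppose that $\rho>0$. The tame fundamental group of $\Gm$ is procyclic of order prime to $p$, and it is generated by the inertia at $0$. By Lemma \ref{Tame} and (c), we can choose $N$ so that the pullback $\CG'$ of $\CG$ under $\zeta\mapsto\zeta^N$ has unipotent monodromy on $\Gm$. Then $H^0(\Gm,\CG')\neq0$.

The family $Y^\circ:=\zeta^{-1}(\Gm)\to\Gm$ is the base change of $f^{-1}(\Gm)\to\Gm$. Since $H^2(\Gm,\Ql)=0$, the Leray spectral sequence gives
$$b_1(Y^\circ)=1+\dim H^0(\Gm,\CG')\geq2.$$
There is an exact sequence
$$0\to H^1(Y,\Ql)\to H^1(Y^\circ,\Ql)\to\bigoplus_G\Ql(-1)\to H^2(Y,\Ql),$$
where $G$ runs through the components of the fibres over $0$ and $\infty$. By Zariski's Lemma, the kernel of the last map is spanned by ${\rm div}(\zeta)$. So $b_1(Y)\geq1$. As $b_1(Y)=2\dim{\rm Alb}(Y)$, the Albanese map of $Y$ is not constant.

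On the other hand, the Albanese map contracts every rational curve. By Lemma \ref{Rat}, it contracts the fibre $\zeta^{-1}(0)$. All the fibres are numerically equivalent, so it contracts each of them. A curve of $Y$ that dominates $E$ is birational to a component of $\zeta^N=\tau^c$, so it is rational and is contracted too. This curve meets every fibre. Hence the Albanese map is constant, a contradiction. $\Box$

\medskip

{\bf Proof of Theorem \ref{Transl}}. The geometric generic fibre of $X\to\PP^1$ is integral, and it has $H^1=0$ by Proposition \ref{Genus}. So its normalization is $\PP^1$, and the normalization map is bijective. By Lemma \ref{Pencil}, this fibre meets the boundary in a single point and is smooth elsewhere. Thus the geometric generic fibre of $f:\A^2\to\A^1$ is an affine line. A form of the affine line over a perfect field is trivial. Hence, for some $q$ and $z:=f^{1/q}$, the algebra $A:=P_2\otimes_{K[f]}K[z]$ satisfies
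\begin{equation}\label{gen}
A\otimes_{K[z]}K(z)=K(z)[v]\qquad\mbox{for some }v\in A.
\end{equation}
Being flat over $K[z]$, the algebra $A$ is a domain. So $A=P_2[f^{1/q}]\subset R$.

We show that $v$ can be chosen with $A=K[z,v]$; the argument is standard, cf.\ \cite{RS}. Extend the nonzero derivation $D:=f_y\der_x-f_x\der_y$ to $A$ by $Dz=0$. Among the elements $v$ that satisfy (\ref{gen}), choose one for which the nonzero ideal $(Dv)A$ is maximal. Suppose that $A\neq K[z,v]$. Clearing denominators, we find $\lambda\in K$ and an element of $K[z,v]$ that is divisible by $z-\lambda$ in $A$ but not in $K[z,v]$. Then $v$ is algebraic over $K$ in the ring
\begin{equation}\label{fibre}
A/(z-\lambda)=P_2/(f-\lambda^q),
\end{equation}
which is a domain by Lemma \ref{Pencil}.(3). So $v=\lambda'+(z-\lambda)v'$ with $\lambda'\in K$ and $v'\in A$. Since $Dv=(z-\lambda)Dv'$, this contradicts maximality.

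Now let $K$ be any perfect field and $A:=P_2[f^{1/q}]$, with $q$ chosen as above for $\oK$. Then $A\otimes_K\oK=\oK[z,v]$. The module $\oK[z]\oplus\oK[z]v$ does not depend on the choice of $v$, so it is Galois invariant and descends to a $K[z]$-submodule of $A$. The quotient of this submodule by $K[z]$ is free of rank one. Lifting a generator, we may take $v\in A$, and then $A=K[z,v]$. Statement 1 follows from (\ref{fibre}). Taking $q$-th powers gives $P_2^q[f]=K[f,v^q]$, which is statement 2. $\Box$

\section{Classification of the embeddings of the line}

We now combine Theorems \ref{Jung} and \ref{Transl}.

\medskip

{\bf Proof of Theorem \ref{Lines}}. $(\Leftarrow)$ The moves (A) clearly preserve embeddings. Let $(\xi,\eta)$ be an embedding with $d\xi/dt=\lambda\in K^*$. Then $K[\xi,\eta^p]$ contains $K[\xi^p,\eta^p]=K[t^p]$. Since $\xi-\lambda t\in K[t^p]$, it also contains $t$.

$(\Rightarrow)$ Let $(\xi,\eta)$ be an embedding, and let $(f)$ be the kernel of the corresponding epimorphism $P_2\to K[t]$. By Theorem \ref{Transl}, $P_2^q[f]=K[f,g]$ for some $q$ and $g$. We use induction on $q$. If $q=1$, then $g,f$ are coordinates, and a move (A) takes $(\xi,\eta)$ to $(t,0)$.

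Let $q>1$, so that $K[f,g]\neq P_2$. By Theorem \ref{Jung}.(1), after a move (A) we may assume that $f\in K[x^p,y]$. Then $f_x=0$, and so $f_y\in K^*$ by Lemma \ref{Pencil}.(3). After scaling, $f=y+H^p$ for some $H\in P_2$. Put
$$P':=K[x,y^{1/p}]=P_2[f^{1/p}],\qquad f':=f^{1/p}=y^{1/p}+H.$$
Then $P'/(f')=P_2/(f)=K[t]$. So $f'$ is a line in the polynomial algebra $P'$, and its embedding is $(\xi,\eta_1)$ with $\eta_1^p=\eta$. Moreover,
$$(P')^{q/p}[f']=P_2^{q/p}[f^{1/p}]=K[f',g^{1/p}].$$
By induction, $(\xi,\eta_1)$ is obtained from $(t,0)$ by the moves. Finally, $t$ is a polynomial in $\xi$ and $\eta_1^p$, and differentiating shows that $d\xi/dt\in K^*$. So $(\xi,\eta_1)\mapsto(\xi,\eta)$ is a move (F). $\Box$

\medskip

The Ruled Residue Theorem \cite{Ohm} states the following. If the residue field of a valuation of a rational function field $F(v)$ is transcendental over the residue field of $F$, then it is a rational function field in one variable over a finite extension of the latter.

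\medskip

{\bf Proof of Corollary \ref{Deg}}. We may assume that $K=\oK$. The equation $f$ of the line is the resultant of $\xi(t)-x$ and $\eta(t)-y$. So, up to a scalar, its leading form for $\deg_{n,m}$ is $(x^m-\lambda y^n)^e$ with $\lambda\in K^*$. Take $q$ and $v$ with $P_2[f^{1/q}]=K[f^{1/q},v]$. Let $F:=K(\zeta)$, where $\zeta^{emnq}=f$. Then $F(x,y)=F(v)$.

Extend the valuation $-\deg_{n,m}$ to $F(v)$. The residues $S,T$ of $x/\zeta^{nq}$ and $y/\zeta^{mq}$ satisfy $S^m-\lambda T^n\in K^*$, and $S^m/T^n$ is transcendental over $K$. By the Ruled Residue Theorem, the residue field is rational over $K$. Let $m',n'$ be the prime-to-$p$ parts of $m,n$. The elements $S^{m/m'}$ and $T^{n/n'}$ generate a function field of genus $\frac12(m'-1)(n'-1)$. By L\"uroth's Theorem, $m'=1$ or $n'=1$. $\Box$

\section{Generators for the group $\Aut_K(\CD(P_2))$}\label{DIFF}

Theorem \ref{AutD} is deduced here from Theorem \ref{Jung}.(3). Write $\CD:=\CD(P_2)\subset{\rm End}_K(P_2)$. We use the following known facts.
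\begin{enumerate}
\item[(d)] $\CD$ is the union of the algebras $\CD_q:={\rm End}_{P_2^q}(P_2)\simeq M_{q^2}(P_2^q)$, see \cite{SVdB}. The centralizer of $P_2$ in $\CD$ is $P_2$.
\item[(e)] An automorphism of a matrix algebra over a unique factorization domain is inner if it is the identity on the centre \cite{RZ}.
\item[(f)] Bavula's Rigidity Theorem \cite[Theorem 1.1]{Bav-Frob}: two $K$-automorphisms of $\CD$ that agree on $x$ and $y$ coincide.
\end{enumerate}

The group $\Aut_K(P_2)$ acts on $\CD$ by conjugation. The map (\ref{Theta}) satisfies $\Theta x=x^p\Theta$ and $\Theta y^p=y\Theta$. By (d), conjugation by $\Theta$ is therefore an automorphism $\theta$ of $\CD$.

Let $\s\in\Aut_K(\CD)$. The finitely generated algebra $\s^{-1}(P_2)$ lies in some $\CD_q$, so it commutes with $P_2^q$. By (d), $\s(P_2^q)\subseteq P_2$. Hence the rule
$$\overline{\s}(f):=\s(f^q)^{1/q}\qquad(f\in R,\ q\gg0)$$
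defines a group homomorphism $\Aut_K(\CD)\to\Aut_K(R)$. It is the natural inclusion on $\Aut_K(P_2)$, and $\overline{\theta}:(x,y)\mapsto(x^p,y^{1/p})$. By (d), it sends the inner automorphisms to the identity.

\begin{lemma}\label{Inner}
If $\overline{\s}=\varphi^j$ for some $j\in\mathbb{Z}$, then $j=0$ and $\s$ is inner.
\end{lemma}

{\it Proof}. Replacing $\s$ by $\s^{-1}$ if necessary, assume that $j\geq0$. For large $q$, we have $\s(x^q)=x^{qp^j}$ and $\s(y^q)=y^q$. So $\s$ maps $\CD_q$ onto the centralizer of $x^{qp^j}$ and $y^q$, which is a matrix algebra of size $q^2p^j$ over its centre. Hence $j=0$. By (e), $\s$ agrees on $\CD_q$ with an inner automorphism of $\CD$. Since $x,y\in\CD_q$, the lemma follows from (f). $\Box$

\medskip

{\bf Proof of Theorem \ref{AutD}}. 1. Let $H$ and $H'=\varphi H\varphi^{-1}$ be the stabilizers in $\Aut_K(R)$ of $K[x,y]$ and $K[x^p,y]$. They are the automorphism groups of these two algebras, and $I=H\cap H'$. Let $\Gamma:=\langle H,\overline{\theta}\rangle$.

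By \cite{vdK}, $H$ is generated by the transposition $\omega$ of $x$ and $y$ and by the maps $\tau:(x,y)\mapsto(\alpha x+\beta,\gamma y+h(x))$. We have $\varphi\omega\varphi^{-1}=\overline{\theta}\omega$, and $\varphi\tau\varphi^{-1}\in H$ because $K$ is perfect. Hence $\Gamma=\langle H,H'\rangle$. As $\varphi$ commutes with $\overline{\theta}$, also $\varphi\Gamma\varphi^{-1}\subseteq\Gamma$.

The map $F:(x,y)\mapsto(x^p,y^p)$ normalizes $H$ and commutes with $\overline{\theta}$. So $\varphi^2=\overline{\theta}F$ normalizes $\Gamma$, and then so does $\varphi$. By Theorem \ref{Jung}.(3),
$$\Aut_K(R)=\Gamma\cdot\langle\varphi\rangle.$$
Thus any $\s\in\Aut_K(\CD)$, after multiplication by an element of $\langle\Aut_K(P_2),\theta\rangle$, satisfies $\overline{\s}=\varphi^j$. It is then inner, by Lemma \ref{Inner}.

2. The argument above identifies the quotient with $\Gamma=\langle H,H'\rangle$. Suppose that the map $H*_IH'\to\Gamma$ is not injective. After conjugation, there is a relation $g_1\cdots g_{2k}=1$ with $k\geq1$, where $g_i\in H\setminus I$ for odd $i$ and $g_i\in H'\setminus I$ for even $i$. Put
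$$Q_0:=K(x,y),\quad Q_1:=K(x^p,y),\quad Q_{i+2}:=Q_i^p,\quad L_i:=g_1\cdots g_i(Q_i).$$
The element $g_{i+1}$ preserves $Q_i$ but not $Q_{i+1}$. Hence, for $0<i<2k$, the fields
$$L_{i+1}\qquad\mbox{and}\qquad L_{i-1}^p=g_1\cdots g_i(Q_{i+1})$$
are distinct subfields of index $p$ in $L_i$. So $L_i=L_{i+1}L_{i-1}^p\subseteq L_{i+1}L_0^p$, and by induction $L_1\subseteq L_{2k}L_0^p$. But $L_{2k}=Q_{2k}\subseteq L_0^p$, so $L_1\subseteq L_0^p$. This is impossible, since $[L_0:L_1]=p$ and $[L_0:L_0^p]=p^2$. $\Box$

\end{document}
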